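\documentclass[11pt,oneside]{amsart}
\usepackage{amssymb}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H}
\newcommand{\U}{\mathcal U}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{bigtheorem}{Theorem}
\renewcommand{\thebigtheorem}{\Alph{bigtheorem}}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Supercritical boundary regularity]{Boundary regularity of Einstein metrics with supercritical Sobolev compactifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A complete Einstein metric of dimension $n+1\ge4$ with smooth conformal infinity is shown to be smoothly or polyhomogeneously conformally compact, after a diffeomorphism, as soon as it has a conformal compactification of class $W^{1,p}$ with $p>(5n+2)/(n+2)$. Thus $W^{1,5}$ suffices in every dimension, without any pointwise bound in the interior. The statement is false for $p<2$.
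\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be the interior of a smooth manifold with boundary $\overline M$, and let $\rho$ be a defining function for $\del M$. A Riemannian metric $g$ on $M$ is called \emph{conformally compact} when $\overline g=\rho^2g$ has a continuous, positive definite extension to $\overline M$. The conformal class that $\overline g$ induces on $\del M$ is its \emph{conformal infinity}. If $g$ is Einstein and this class is smooth, one expects $\overline g$ to have, in suitable coordinates, the expansion computed formally by Fefferman and Graham \cite{FG}. We ask how much must be known about $\overline g$ beforehand.

Anderson \cite{An03} obtained the expansion in dimension four, starting from $\overline g\in W^{2,p}$ with $p>4$. Chru\'sciel, Delay, Lee and Skinner \cite{CDLS} obtained it in all dimensions, starting from $\overline g\in C^2$. Conformal infinities of finite regularity were treated by Helliwell \cite{He} in even dimensions and by Jin \cite{Jin} in dimension four. The weakest hypothesis we know of in the literature is that of Biquard and Herzlich \cite{BH}. Their theorem is local, and assumes that $g$ approaches a model metric like a positive power of $\rho$ in the intrinsic $C^{1,\alpha}$ norm. In all these results $\overline g$ is at least H\"older continuous, so that $g$ is from the outset a small perturbation of a model near the boundary.

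We show that regularity persists far below the threshold of continuity. A $W^{1,p}$ tensor is forced to be continuous only when $p>\dim M$, whereas the exponent we need is less than $5$ in every dimension. Under our hypothesis $\overline g$ may be unbounded or nearly degenerate on a set that accumulates at every boundary point, and there is no initial bound on the curvature or the injectivity radius of $g$.

As in \cite{CDLS}, we work on a collar. Let $Y$ be a closed connected manifold of dimension $n\ge3$ with a smooth metric $\gamma$, and put
\[
\overline M=Y\times[0,1),\quad M=Y\times(0,1),\quad M_R=Y\times(0,R],\quad \overline M_R=Y\times[0,R],
\]
with $\rho$ the second coordinate. We say that a smooth metric $g$ on $M$ is \emph{conformally compact of class $W^{1,p}+C^0$ with conformal infinity $[\gamma]$} if
\begin{itemize}
\item on $\overline M_{1/2}$, $\overline g$ is the sum of a $W^{1,p}$ tensor field and a continuous one;
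\item its trace $\overline g_0$ on $\del M$ is bounded and uniformly positive definite, and $\overline g_0|_{TY}$ is a multiple of $\gamma$ almost everywhere.
\end{itemize}
Either summand may be zero. A partially defined map $F$ from $M$ to $M$ \emph{has the identity as boundary value} if $F(x,\eps y)\to(x,0)$ in measure on $Y\times[1,2]$ as $\eps\to0$. Points where $F$ is undefined count as exceptional.

\begin{bigtheorem}\label{A}
Let $g$ be a smooth metric on $M$ with $\Ric(g)=-ng$, such that $(M_{1/2},g)$ is complete as a metric space. Suppose that $g$ is conformally compact of class $W^{1,p}+C^0$ with conformal infinity $[\gamma]$, where
\begin{equation}\label{pn}
p>p_n:=\frac{5n+2}{n+2}.
\end{equation}
Then there is a diffeomorphism $\Phi$ of some $M_R$ onto a neighborhood of the end $\rho=0$ of $M$ such that
\begin{equation}\label{normal}
\Phi^*g=\rho^{-2}(d\rho^2+G(\rho)),\qquad G(0)=\gamma,
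\end{equation}
where the metrics $G(\rho)$ on $Y$ have the following regularity:
\begin{enumerate}
\item[(a)] if $\dim M$ is even, $G$ is smooth on $\overline M_R$;
\item[(b)] if $\dim M$ is odd, $G(\rho)=\varphi(\rho,\rho^n\log\rho)$ with $\varphi(\rho,z)$ smooth in all variables, and $G$ is smooth exactly when $\del_z\varphi(0,0)=0$.
\end{enumerate}
The map $\Phi^{-1}$ has the identity as boundary value. If $\overline g$ and $\overline g^{-1}$ are bounded, then $\Phi$ extends to a bi-Lipschitz embedding of $\overline M_R$ that fixes $\del M$ pointwise.
\end{bigtheorem}

The proof never uses the topology of the region where $g$ is far from the model. It therefore allows a closed subset of the boundary near which nothing is assumed except completeness.

\begin{bigtheorem}\label{B}
Let $(X,g)$ be a connected $(n+1)$-manifold with compact, possibly empty, boundary, complete as a metric space, with $\Ric(g)=-ng$. Let $S\subset Y$ be a closed set of finite Hausdorff measure in dimension $n(n-2)/(n+2)$. Let $\mathcal O\subset\overline M$ be a neighborhood of $(Y\setminus S)\times\{0\}$ and $\iota\colon\mathcal O\cap M\to X$ a smooth embedding. Suppose that, locally near each point of $Y\setminus S$, $\iota^*g$ is conformally compact of class $W^{1,p}+C^0$ with conformal infinity $[\gamma]$, for a fixed $p>p_n$.

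Then there is a diffeomorphism $\Phi$ of some $M_R$ onto a neighborhood of an end of $X$ for which \eqref{normal}, {\rm(a)} and {\rm(b)} hold, and $\Phi^{-1}\circ\iota$ has the identity as boundary value.
\end{bigtheorem}

\noindent{\it Remark.} Example \ref{ex1} shows that Theorem \ref{A} fails for every $p<2$. By Theorem \ref{B}, closed submanifolds of codimension at least $4$ are removable, and so are those of codimension $3$ if $n\le6$. Example \ref{ex2} shows that codimension $2$ is not enough. So the range of codimensions is sharp for $3\le n\le6$.

\medskip

The proof has four steps. First, volume comparison replaces $\iota$ by an embedding that is asymptotically isometric to a model outside a thin set. Second, we pass to the harmonic map gauge, as in \cite{CDLS}, and show that the perturbation decays faster than $\rho^2$ in an integral norm. Third, we deduce that the distance from any point $q\in X$ defines a weak subsolution of the Yamabe equation on all of $Y$, whose volume is at most that of the round sphere, up to a small error. Fourth, the sharp Sobolev inequality forces these subsolutions to become standard bubbles when they concentrate. The center and scale of the bubble then serve as new coordinates for $q$, and in these coordinates the thin set has disappeared. We arrive at a $C^2$ compactification and finish by quoting \cite{CDLS}.

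The idea of playing volume comparison against the Yamabe constant at infinity is due to Dutta and Javaheri \cite{DJ} and to Li, Qing and Shi \cite{LQS}; see also \cite{Jin2}. In dimension four, Mazurowski, Wang, Yao and Zhou \cite{MWYZ} use a distributional inequality for an exponential of the distance to prove a Liouville theorem. For rigidity with Euclidean conformal infinity under curvature hypotheses, see \cite{LW}. These arguments use a regular compactification near the boundary points concerned. Here the inequality must be proved before a single regular boundary point is known to exist.

We do not determine the optimal exponent: the range $2\le p\le p_n$, which includes the energy class $W^{1,2}$, remains open. We also leave aside $\dim M=3$, where \eqref{pn} would force $\overline g$ to be continuous.

\section{M\"obius charts and thin sets}

We work in the setting of Theorem \ref{B}. Since $p_n-1=4n/(n+2)$ lies between $2$ and $n$, we may fix $c$ with
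\begin{equation}\label{c}
2<\frac{4n}{n+2}<c<\min\{p-1,n\}.
\end{equation}
Let $P$ be the Schouten tensor of $\gamma$ and $J=\tr_\gamma P$. For $R_0$ small, the metric
\[
h=\rho^{-2}(d\rho^2+\gamma-\rho^2P)
\]
on $M_{R_0}$ satisfies $\Ric(h)\le-h$, and $\Ric(h)+nh$ is $O(\rho^3)$ with all its covariant derivatives \cite{FG}. Norms and distances on $M$ refer to $h$ unless otherwise stated. We write $\Delta=\operatorname{div}\operatorname{grad}$, $t=\log\rho$ and $d\mu=dv_\gamma\,dt$.

The letter $\Omega$ denotes an arbitrary open set with compact closure in $Y\setminus S$. Each construction can be carried out on a slightly larger set, and we do so without comment.

Let $(\Hy,h_0)$ be the upper half-space, with $h_0=y^{-2}(dy^2+|d\xi|^2)$ and $o=(0,1)$. The \emph{M\"obius chart} at $m=(x,\rho)$ is
\[
\Theta_m(\xi,y)=(\exp_x(\rho\xi),\rho y),
\]
where $T_xY$ is identified isometrically with $\R^n$. As $m\to\del M$, $\Theta_m^*h\to h_0$ smoothly on compact sets.

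A function $F\ge0$ on $\Omega\times(0,R]$ has \emph{order} $\theta$ if $F\rho^{-\theta'}$ is $\mu$-integrable over compact subsets of $\Omega$, down to $\rho=0$, for every $\theta'<\theta$. We use the same term for functions of $t$. By H\"older's inequality, $F^s$ then has order $s\theta$ for $0<s\le1$.

For $Z\subset M$ let $Z^r$ be its $r$-neighborhood. We call $Z$ \emph{$\theta$-thin} if $\int_{Z^1}\rho^{-\theta}d\mu<\infty$. Since $h$ has bounded geometry, every $Z^r$ is then $\theta$-thin. If $\theta>0$, then for almost every $x$ the vertical line over $x$ misses $Z$ near $\rho=0$.

For $m=(x,\rho)$ put $T_j(m)=B_\gamma(x,j\rho)\times(0,j\rho)$.

\begin{lemma}\label{thin}
Let $\nu$ be a finite measure on $M_{R_0}$, and let $0<\theta<\theta'$. There is a closed $\theta$-thin set $Z$ such that, for every $j$,
\[
e_j(m):=\rho(m)^{\theta'-n}\nu(T_j(m))\to0\quad\text{as $m\to\del M$ outside $Z$.}
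\]
\end{lemma}

\begin{proof}
Fubini's theorem gives $\int e_j\rho^{-\theta}d\mu\le C_j\int_0^1\rho^{\theta'-\theta-1}d\rho<\infty$. Also $e_j(m)\le Ce_{Cj}(m')$ when $d(m,m')\le1$. Hence $\{e_j>1/j\}$ is $\theta$-thin. Take for $Z$ the closure of $\bigcup_j\{e_j>1/j\}\cap M_{R_j}$, with $R_j\to0$ fast enough.
\end{proof}

We shall twice need to smooth a map. \emph{Asymptotic charts} for a Riemannian manifold $N$ are embeddings $\alpha_j$ into $N$ of balls exhausting $\Hy$, such that the pulled-back metrics converge to $h_0$ smoothly on compact sets. A Borel map $f$ from a subset of $N$ to $N'$ is \emph{asymptotically isometric along} a sequence $m_j\in N$ if every subsequence has a further subsequence with asymptotic charts $\alpha_j,\alpha_j'$ for $N,N'$ such that $\alpha_j^{-1}(m_j)$ is bounded and $\alpha_j'^{-1}f\alpha_j\to\mathrm{id}$ locally in measure.

Fix a smooth nonincreasing function $\kappa$ equal to $1$ near $0$ and supported in $[0,1)$. Define $f^\sharp(m)$ to be the maximum point, when it is unique, of
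\begin{equation}\label{sharp}
z\mapsto\int_N\kappa(d(z,f(m')))\,\kappa(d(m,m'))\,dv(m').
\end{equation}

\begin{lemma}\label{smooth}
With such charts, $\alpha_j'^{-1}f^\sharp\alpha_j$ is defined and smooth on any given compact set for large $j$, and converges smoothly to the identity.
\end{lemma}

\begin{proof}
In the charts, \eqref{sharp} converges smoothly on compact sets, as a function of $(m,z)$, to
\[
\langle\kappa_m,\kappa_z\rangle_{L^2}=\|\kappa_m\|^2-\tfrac12\|\kappa_m-\kappa_z\|^2,\qquad\kappa_z=\kappa(d(z,\cdot)).
\]
It tends to zero uniformly for $z$ outside the image of $B(m,3)$. Since $z\mapsto\kappa_z$ is an injective immersion of $\Hy$ into $L^2$, the limit has a unique maximum, at $z=m$, and this maximum is nondegenerate. Apply the implicit function theorem.
\end{proof}

Finally, we use two facts about noncollapsed pointed Gromov--Hausdorff limits of $(X,q_j)$ with $d(q_j,\del X)\to\infty$. The volume measures converge to the Hausdorff measure $\mathcal H^{n+1}$ \cite[Theorem 5.9]{CC}. Near a point of the limit with volume density $1$, the limit is a smooth Einstein manifold and the convergence is smooth \cite{An90}, \cite[Section 7]{CC}.

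\section{A preliminary normalization}

Let $\overline g=\rho^2\iota^*g$, and write its trace as
\[
\overline g_0=N^2d\rho^2+\lambda^2\gamma(dx+b\,d\rho,\;dx+b\,d\rho).
\]
The functions $N^{\pm1},\lambda^{\pm1}$ and the vector field $b$ are locally bounded on $Y\setminus S$. Let $\lambda_\rho(x)$ and $b_\rho(x)$ be their averages against the normalized kernel $\kappa(d_\gamma(x,\cdot)/\rho)$, using parallel transport for $b$. Put
\[
A(x,\rho)=\bigl(\exp_x(-\rho\lambda_\rho b_\rho),\,\rho\lambda_\rho\bigr),\qquad f=\iota\circ A.
\]
Over $\Omega$, the map $A$ moves points a bounded distance.

Let $\overline g_1$ be the $W^{1,p}$ summand of $\overline g$ near $\overline\Omega$. Apply Lemma \ref{thin} with $\theta=c$, $\theta'=p-1$ and $d\nu=(|\overline g_1|^p+|\del\overline g_1|^p)\,dv_\gamma\,d\rho$. Let $Z$ be the resulting $c$-thin set.

\begin{lemma}\label{asym}
The map $f$ is asymptotically isometric along every sequence $m_j\to\del M$ that lies over $\Omega$ and outside $Z$. The charts on $M$ can be taken to be $\Theta_{m_j}$.
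\end{lemma}

\begin{proof}
We pass to subsequences freely. In the charts $\Theta_{m_j}$, the gradients of the components of $\overline g_1$ tend to zero in $L^p$ on bounded subsets of the closed half-space. So does the oscillation of the continuous summand. By the Poincar\'e and trace inequalities and the boundedness of $\overline g_0$, the components of $\overline g$ and of $\overline g_0$ converge in $L^1_{\rm loc}$ to the same constant matrix. Hence $N,\lambda,b$ converge to constants, and $A$ converges smoothly on compact sets to $(\xi,y)\mapsto(\xi-y\lambda b,\lambda y)$. Therefore $\phi_j=f\circ\Theta_{m_j}$ is eventually an embedding on each compact set, and
\[
\phi_j^*g\to g_\infty=y^{-2}(N^2dy^2+|d\xi|^2)\quad\text{in }L^1_{\rm loc}(\Hy).
\]
In the rest of the proof $\Hy$ carries $g_\infty$, which has constant curvature $-N^{-2}$.

Integration along $g_\infty$-geodesics gives
\[
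d_g(\phi_j(a),\phi_j(a'))\le d(a,a')+\eps_j(a,a'),\qquad\eps_j(a,a')=\int_{[a,a']}|\phi_j^*g-g_\infty|\,ds.
\]
Here $\eps_j\to0$ in $L^1_{\rm loc}(\Hy\times\Hy)$, and we may assume that $\eps_j\to0$ almost everywhere. Choose a dense sequence $a_i$ such that $\eps_j(a_i,\cdot)\to0$ almost everywhere and $\eps_j(a_i,a_l)\to0$ for $i\ne l$.

Put $q_j=\phi_j(a_1)$. The part of $\phi_j(B(a_1,1))$ lying in $B(q_j,2)$ has volume bounded below. Along a subsequence these sets are disjoint, because $\iota$ is injective. Thus $q_j$ leaves every compact set, and $(X,q_j)$ converges to a noncollapsed limit $X_\infty$. A diagonal argument on the points $a_i$ shows that $\phi_j$ converges almost everywhere to a $1$-Lipschitz map $\phi\colon\Hy\to X_\infty$. By Fatou's lemma and the injectivity of $\phi_j$,
\begin{equation}\label{push}
\phi_*(dv_{g_\infty})\le\mathcal H^{n+1}.
\end{equation}

What follows is the usual Lipschitz--volume rigidity argument (compare \cite{BI}). By \eqref{push}, balls centered on $\phi(\Hy)$ have at least Euclidean volume. So $X_\infty$ is smooth, and the convergence is smooth, near $\phi(\Hy)$. The map $\phi$ is injective, since otherwise some volume density would be at least $2$.

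If $d(a,a')=2r$, then \eqref{push} shows that $B(\phi(a),r)\cup B(\phi(a'),r)$ has at least twice the volume of a Euclidean ball of radius $r$. Consequently $d(\phi(a),\phi(a'))\ge(2-o(1))r$ as $r\to0$, locally uniformly. Thus $\phi$ is open, by invariance of domain, and preserves lengths. It is therefore a Riemannian isometry onto its image. As $g_\infty$ is complete, the image is all of $X_\infty$. The Einstein equation gives $N=1$, and the smooth convergence supplies the charts $\alpha_j'$.
\end{proof}

\begin{proposition}\label{prelim}
For $R$ small, $\Psi=f^\sharp$ is a smooth embedding of $(\Omega\times(0,R))\setminus Z$ into $X$. As $m\to\del M$ in this set, $\Psi(m)$ leaves every compact set, and $\Psi^*g-h$ tends to zero with all its derivatives.
\end{proposition}

\begin{proof}
Everything except injectivity follows from Lemmas \ref{smooth} and \ref{asym}. Suppose that $\Psi(m_j)=\Psi(m_j')$, where $m_j\ne m_j'$ both tend to $\del M$. By Lemma \ref{smooth}, $d(m_j,m_j')\to\infty$. Then $f(B(m_j,1))$ and $f(B(m_j',1))$ are disjoint, because $A$ moves points a bounded distance and $\iota$ is injective. But each of these sets fills all but $o(1)$ of the volume of $B(\Psi(m_j),1)$, a contradiction.
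\end{proof}

The definition of $\Psi$ does not involve $\Omega$, although $Z$ and $R$ depend on it.

\section{The harmonic map normalization}

The following is the gauge construction of \cite[Section 4]{CDLS}, with no rate of decay.

\begin{lemma}\label{gauge}
Let $\widetilde g$ be a smooth metric on $M_{R_0}$, close enough to $h$ in $C^2$, such that $\widetilde g-h$ tends to zero at $\del M$ with all its derivatives. There is a diffeomorphism $H$ of $M_{R_0}$, with $d(H(m),m)\to0$ at $\del M$, such that $\widehat g=H_*\widetilde g$ satisfies
\begin{equation}\label{gauged}
\begin{gathered}
\widehat g-h\to0\text{ at $\del M$ with all its derivatives,}\\
\mathrm{id}\colon(M_{R_0},\widehat g)\to(M_{R_0},h)\text{ is harmonic.}
\end{gathered}
\end{equation}
\end{lemma}

\begin{proof}
We seek a harmonic map $H=\exp v$ from $\widetilde g$ to $h$, with $v=0$ on $Y\times\{R_0\}$. Let $c^{l,\alpha}$ be the space of sections whose $C^{l,\alpha}$ norms on unit balls are bounded and tend to zero at $\del M$. The tension field is a $C^1$ function of $(v,\widetilde g-h)\in c^{2,\alpha}\times c^{1,\alpha}$ near $(0,0)$, with values in $c^{0,\alpha}$. Its derivative in $v$ at $(0,0)$ is $L_1=\nabla^*\nabla-\Ric(h)$.

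Kato's inequality gives $\Delta|v|\ge|v|-|L_1v|$. Solving Dirichlet problems on an exhaustion, and using the maximum principle with barriers $\eps+C\rho$ and the Schauder estimates, we see that $L_1\colon c^{2,\alpha}\to c^{0,\alpha}$ is an isomorphism. The implicit function theorem gives a small solution $v$. The map $H$ is proper, $C^1$-close to the identity and equal to it on $Y\times\{R_0\}$, so it is a diffeomorphism. Interior estimates show that all derivatives of $v$ tend to zero at $\del M$.
\end{proof}

Apply this to $\widetilde g=h+\chi(\Psi^*g-h)$. Here $\chi$ is a cutoff function with bounded derivatives, supported in the domain of $\Psi$ and very near $\del M$, and equal to $1$ over $\Omega$ outside $Z^1$ when $\rho$ is small. Put $\widehat\Psi=\Psi\circ H^{-1}$, replace $Z$ by the closure of $Z^2$, and decrease $R$. We obtain a metric $\widehat g$ satisfying \eqref{gauged} and an isometric embedding
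\begin{equation}\label{U}
\widehat\Psi\colon(U,\widehat g)\to(X,g),\qquad U=(\Omega\times(0,R))\setminus Z,
\end{equation}
with $d_g(\widehat\Psi,\Psi)\to0$ as $\rho\to0$ in $U$.

\section{Decay}

In this section $\widehat g$ is any metric that satisfies \eqref{gauged} and is Einstein on $(\Omega\times(0,R))\setminus Z$, where $Z$ is $c$-thin. We take as unknown the difference of the \emph{inverse} metrics,
\[
k=\widehat g^{-1}-h^{-1}.
\]
Let $Q(g)=\Ric(g)+ng-\delta_g^*(\Delta_{gh}\mathrm{id})$ be the gauged Einstein operator of \cite{CDLS,Lee}. Over $\Omega$ we have
\begin{equation}\label{Q}
|Q(\widehat g)|\le C\,1_Z,\qquad|Q(h)|\le C\rho^3.
\end{equation}
On $\Hy$, the linearization of $2Q$ with respect to the metric is
\[
L=\Delta_L+2n=\nabla^*\nabla-2+2h_0\tr.
\]
Since $0$ is an indicial root of $L$, linear theory gives no rate of decay for $k$. We get one from an energy estimate.

\begin{lemma}\label{energy}
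Near each point of $\Omega$, $|k|^2$ has positive order.
\end{lemma}

\begin{proof}
Choose a local $\gamma$-orthonormal frame $E_\alpha$, and put $D_0=\rho\del_\rho$, $D_\alpha=\rho E_\alpha$. Greek indices run from $1$ to $n$ and Roman ones from $0$ to $n$. Regard $k$ as the matrix of its components in this frame, on which the $D_i$ act entrywise. Up to errors $O(\rho)$, the frame is orthonormal and satisfies the relations $[D_0,D_\alpha]=D_\alpha$, $[D_\alpha,D_\beta]=0$ of the standard frame on $\Hy$. Thus \eqref{Q} becomes
\[
\mathcal F(k,Dk,D^2k)=O(1_Z+\rho),
\]
where $\mathcal F$ is the expression for $-2Q$ on $\Hy$. Its linearization at $k=0$ is
\[
L=-D_0^2+nD_0-\sum_\alpha(D_\alpha+\Gamma_\alpha)^2-2+2h_0\tr,
\]
where
\[
(\Gamma_\alpha k)_{ij}=\delta_{i0}k_{\alpha j}+\delta_{j0}k_{i\alpha}-\delta_{i\alpha}k_{0j}-\delta_{j\alpha}k_{i0}.
\]

Write $k=k^\top+k^\perp$, where $k^\top$ is the trace-free part of the block $(k_{\alpha\beta})$, and put $z=(Dk,k^\perp)$. Call two expressions equivalent, written $\equiv$, if they differ by $\sum_iD_iK^i+O(\rho)$ with $K^i=O(|k||z|)$.

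\smallskip
\emph{The linear term.} Suppose first that $k$ is trace-free, and put $\nu_j=k_{0j}$ and $\delta_j=D_ik_{ij}$. The formula for $\Gamma_\alpha$ gives
\[
\sum_\alpha|\Gamma_\alpha k|^2-2|k|^2=2(n+1)|\nu|^2,\qquad\sum_\alpha\langle D_\alpha k,\Gamma_\alpha k\rangle\equiv-4\,\nu\cdot\delta.
\]
Hence
\begin{equation}\label{q1}
\langle Lk,k\rangle-\tfrac n2D_0|k|^2\equiv|Dk|^2-8\,\nu\cdot\delta+2(n+1)|\nu|^2.
\end{equation}
Let $T_{ijl}=D_ik_{jl}-D_jk_{il}$. Then $|Dk|^2=\frac12|T|^2+D_ik_{jl}D_jk_{il}$, and the commutation relations give
\[
D_ik_{jl}D_jk_{il}\equiv|\delta|^2-k_{jl}[D_i,D_j]k_{il}\equiv|\delta|^2+2\,\nu\cdot\delta.
\]
Since $\sum_{i\ne j}T_{iji}=\delta_j$ for each $j$, we have $\frac12|T|^2\ge|\delta|^2/n$. So \eqref{q1} is also equivalent to an expression that is at least
\[
\tfrac{n+1}n|\delta|^2-6\,\nu\cdot\delta+2(n+1)|\nu|^2.
\]
This form is positive definite, because $2(n+1)^2>9n$ for $n\ge3$. A convex combination of the two expressions, with a small weight on the right side of \eqref{q1}, dominates $|Dk|^2+|\nu|^2$.

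On multiples of $h_0$, $L$ acts as $-\Delta+2n$. Thus for general $k$, the expression $\langle Lk,k\rangle-\frac n2D_0|k|^2$ is equivalent to one that is at least $2c_0|z|^2$, with $c_0>0$. The computation also shows that the zeroth-order part $V$ of $L$ annihilates $k^\top$ and is positive definite on $k^\perp$.

\smallskip
\emph{The nonlinear terms.} If $k=k^\top$ is constant, the corresponding metric on $\Hy$ is $y^{-2}(dy^2+G)$, with $G$ constant and $\tr G^{-1}=n$. This metric is hyperbolic, and the trace condition says exactly that the identity map to $h_0$ is harmonic. So $\mathcal F(k^\top,0,0)=0$. As $\mathcal F$ is quasilinear, it follows that
\[
\mathcal F=a(k)D^2k+b(k)z+O(|z|^2),\qquad a(0)D^2k+b(0)z=Lk.
\]
The quantities $D^2k$, $D_0k^\perp$ and $D_\alpha k=[D_0,D_\alpha]k$ are linear combinations of components of $Dz$. The remaining components of $z$ enter $Lk$ through the invertible expression $nD_0k^\top+Vk^\perp$. For small $k$ we can therefore solve the equation for them, and obtain
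\[
z=\mathcal C(k)Dz+O(|z|^2+1_Z+\rho)
\]
with $\mathcal C$ smooth. Substituting this in $(b(k)-b(0))z$ gives
\[
\langle\mathcal F-Lk,k\rangle=\mathcal B(k)Dz+O(|k||z|^2+1_Z+\rho),
\]
where $\mathcal B$ is smooth and vanishes to second order at $0$. By the Leibniz rule, $\mathcal B(k)Dz\equiv O(|k||z|^2)$. Since $k\to0$, we conclude that for small $\rho$
\[
c_0|z|^2+\tfrac n2D_0|k|^2\le\sum_iD_iK^i+C(1_Z+\rho),\qquad|K^i|\le C|k||z|.
\]

\smallskip
\emph{Integration.} Take a cutoff function $\zeta\ge0$ on $Y$, and put
\[
I(\tau)=\int_{t=\tau}\zeta|k|^2dv_\gamma,\qquad\mathcal N(\tau)=\int_{t<\tau}\zeta|z|^2d\mu.
\]
Integrate the last inequality against $\zeta\,d\mu$ over $\{t<\tau\}$. The terms $D_\alpha K^\alpha$ contribute $O(e^\tau)$, as does $1_Z$, and there is no boundary term at $-\infty$. Thus $\mathcal N$ is finite, and
\[
c_0\mathcal N+\tfrac n2I\le C(I\mathcal N')^{1/2}+Ce^\tau.
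\]
Hence $\mathcal N+I\le C_1(\mathcal N'+e^\tau)$ for some $C_1>1$. This gives first $\mathcal N=O(e^{\tau/C_1})$, and then $\int_{-\infty}^\tau I=O(e^{\tau/C_1})$.
\end{proof}

\begin{proposition}\label{decay}
For $1<\sigma<\infty$, the function $(|k|+|\nabla k|+|\nabla^2k|)^\sigma$ has order $\min\{3\sigma,c\}$ over $\Omega$. If $\Omega=Y$ and $Z=\emptyset$, then $\widehat g$ is conformally compact of class $C^2$.
\end{proposition}

\begin{proof}
Regard $\Hy$ as the ball. Let $W^l_\delta$ be Lee's weighted Sobolev space $H^{l,\sigma}_{\delta-n/\sigma}$. Near a boundary point, it consists of the tensors whose first $l$ covariant derivatives lie in $\rho^\delta L^\sigma(d\mu)$. By \cite[Theorems A, C and Proposition D]{Lee}, $L$ has indicial radius $n/2$ and no $L^2$ kernel on $\Hy$, and
\[
L\colon W^2_\delta\to W^0_\delta\quad\text{is an isomorphism for }0<\delta<n.
\]

Use normal coordinates at $x_0\in\Omega$ to identify a neighborhood of $(x_0,0)$ with a half-ball in $\overline\Hy$. Write $-2(Q(\widehat g)-Q(h))=(L+B)k$, where $B$ is a linear operator of second order. The coefficients of $B$ are as small as we like in $L^\infty$ if the half-ball is small. Extend $B$ by zero. For any finite list of weights in $(0,n)$, we may then assume that $L+B$ is an isomorphism at each of them. If $\zeta$ is a cutoff function in the half-ball, smooth up to the boundary, then \eqref{Q} gives
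\[
|(L+B)(\zeta k)|\le C\bigl(1_Z+\rho^3+\rho|k|+\rho|\nabla k|\bigr)\,1_{\operatorname{supp}\zeta}.
\]

All derivatives of $k$ are bounded. So Lemma \ref{energy} and interpolation on unit balls show that $k$ lies locally in $W^2_\delta$ for some $\delta>0$. Suppose that $\delta<\delta'\le\delta+1$ and $\delta'<\min\{3,c/\sigma\}$. The right side above then lies in $W^0_{\delta'}$. Since $W^2_{\delta'}\subset W^2_\delta$ and $L+B$ is invertible at both weights, $\zeta k\in W^2_{\delta'}$. Finitely many such steps, with shrinking cutoffs, prove the first assertion.

If $Z=\emptyset$ we reach every $\delta<3$, for every $\sigma$. Taking $\sigma$ large and interpolating again, we get $|k|+|\nabla k|+|\nabla^2k|=O(\rho^{5/2})$. So the components of $\rho^2(\widehat g-h)$ in coordinates on $\overline M$, and their first two derivatives, are $O(\rho^{1/2})$.
\end{proof}

\section{Boundary values of distance functions}

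After removing a small ball and shrinking $\mathcal O$, we may assume that $\del X\ne\emptyset$. For $q\in X$ put
\[
r_*=d_g(\cdot,\del X),\qquad r_q=\min\{d_g(q,\cdot),\;r_*(q)+r_*\}.
\]
Then $r_q=r_*$ for $q\in\del X$, and $|dr_q|=1$ almost everywhere. Where $r_q<r_*(q)+r_*$, minimizing paths to $q$ avoid $\del X$. The Laplacian comparison theorem therefore gives
\begin{equation}\label{lap}
\Delta r_q\le n+\ell,\qquad\ell:=n\coth(\min\{r_q,r_*\})-n,
\end{equation}
in the sense of distributions, away from $q$ and $\del X$.

Consider the set of points reached from $q$ by minimizing geodesics of length less than $T$ that avoid $\del X$. By the Bishop--Gromov theorem, its volume divided by that of a hyperbolic ball of radius $T$ decreases to a limit $\vartheta(q)\in[0,1]$. Also $\Vol\{r_*<T\}\le Ce^{nT}$. Hence $\lambda^n\Vol\{2e^{-r_q}>\lambda\}$ is bounded, and
\begin{equation}\label{vol}
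\limsup_{\lambda\to0}\,n\lambda^n\Vol\{2e^{-r_q}>\lambda\}\le|S^n|\vartheta(q)+Ce^{-nr_*(q)},
\end{equation}
with $C$ independent of $q$.

\begin{lemma}\label{u}
There is a set of full measure in $Y$ on which, for all $q\in X$, the limit
\[
u_q(x)=\lim_{\rho\to0}2\rho^{-1}e^{-r_q(\Psi(x,\rho))}\in(0,\infty)
\]
exists and has the following properties:
\begin{enumerate}
\item[(i)] $\log u_q(x)$ is a $1$-Lipschitz function of $q$;
\item[(ii)] if $\tau<r_*(q)$, there is a point $q'$ with $d_g(q,q')=\tau$ and $u_{q'}(x)=e^\tau u_q(x)$;
\item[(iii)] $\int_Yu_q^n\,dv_\gamma\le|S^n|\vartheta(q)+Ce^{-nr_*(q)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $\Omega$ we may replace $\Psi$ by $\widehat\Psi$, and we identify $U$ with its image under \eqref{U}. Put $u=2\rho^{-1}e^{-r_q}$ on $U$. For almost every $x\in\Omega$, the vertical line over $x$ eventually lies in $U$, and $\int|k|\,dt<\infty$ along it by Proposition \ref{decay}. On such a line,
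\begin{equation}\label{mono}
\del_t\log u\le|\del_t|_{\widehat g}-1\le C|k|.
\end{equation}
So the limit exists in $(0,\infty]$. Substituting $\rho=\lambda y$ and using Fatou's lemma, we get
\[
\liminf_{\lambda\to0}\lambda^n\Vol(U\cap\{\rho u>\lambda\})\ge\int_\Omega\int_{1/u_q}^\infty y^{-n-1}dy\,dv_\gamma=\frac1n\int_\Omega u_q^n\,dv_\gamma.
\]
Since $\Omega$ is arbitrary and $S$ is a null set, \eqref{vol} gives (iii). Property (i) holds before passing to the limit, and shows that the set where $u_q$ is finite does not depend on $q$. For (ii), move $q$ a distance $\tau$ along a path realizing $r_q(\Psi(x,\rho))$, and take a limit point as $\rho\to0$.
\end{proof}

Write $u_*$ for $u_q$ with $q\in\del X$, and put $s_0=(n-2)/2$.

\begin{proposition}\label{sub}
The functions $w_q=u_q^{s_0}$ are bounded in $H^1(Y)$, uniformly in $q$. They satisfy, in the sense of distributions on all of $Y$,
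\begin{equation}\label{yamabe}
-\Delta_\gamma w_q+s_0Jw_q\le\tfrac{n(n-2)}4(u_q^2+u_*^2)\,w_q.
\end{equation}
\end{proposition}

\begin{proof}
Fix $q$ and $\Omega$, and work on $U$ with the metric $\widehat g$. Let $u=2\rho^{-1}e^{-r_q}$ as above, and let $v=2\rho^{-1}e^{-r_*}$. Take $R$ so small that $r_q,r_*\ge1$ on $U$. Choose a cutoff function $\chi$, with bounded derivatives, that vanishes on $Z^1$ and equals $1$ outside $Z^2$. Put
\[
\mathcal R=|k|+|\nabla k|+\rho^3+1_{Z^2}.
\]
All integrals below are over compact subsets of $\Omega$, intersected with the support of $\chi$.

The function $\psi=\log u$ has bounded gradient, and $\Vol\{\rho u>\lambda\}\le C\lambda^{-n}$. As $\widehat\Psi$ is injective, the set of $x$ where $u(x,\rho)>\Lambda$ has $\gamma$-volume at most $C\Lambda^{-n}$, uniformly in $\rho$. The same holds for $v$. Hence
\begin{equation}\label{La}
\sup_\rho\int(u^a+v^a)\,dv_\gamma<\infty\qquad\text{for all }0<a<n.
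\end{equation}

\smallskip
\emph{A differential inequality.} We have $|dt|^2=1+O(\mathcal R)$ and $\Delta t=-n-J\rho^2+O(\mathcal R)$. Put $\omega=\frac12|d\psi|^2$. The equation $|d\psi+dt|=1$ and \eqref{lap} give
\[
\langle d\psi,dt\rangle=-\omega+O(\mathcal R),\qquad\Delta\psi\ge J\rho^2-\ell-C\mathcal R.
\]
For $s_0<s<n$ and $\beta=n-2s$, it follows that
\begin{equation}\label{div}
\operatorname{div}(\rho^nu^s\nabla\psi)\ge\rho^nu^s(J\rho^2-\ell-\beta\omega-C\mathcal R).
\end{equation}
Write $dv_{\widehat g}=\rho^{-n}\varpi\,d\mu$, so that $\varpi=1+O(|k|+\rho^2)$. For $0\le\zeta\in C_c^\infty(\Omega)$, define the following functions of $t$:
\begin{align*}
I&=-\int\chi\zeta u^s\langle d\psi,dt\rangle\varpi\,dv_\gamma,\qquad\mathcal E=\int\mathcal Ru^s\,dv_\gamma,\\
\mathcal A&=\int\chi u^s\bigl(s^{-1}\Delta_\gamma\zeta-J\zeta+\rho^{-2}\ell\varpi\zeta\bigr)\,dv_\gamma.
\end{align*}
Then
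\begin{equation}\label{I}
I=\int\chi\zeta u^s\omega\varpi\,dv_\gamma+O(\mathcal E).
\end{equation}
Test \eqref{div} with $\chi\zeta$ times a function of $t$. Terms containing $d\chi$ are $O(\mathcal E)$. Since $|d\zeta|=O(\rho)$, an integration by parts on $Y$ gives
\[
\int\chi u^s\langle d\psi,d\zeta\rangle\varpi\,dv_\gamma=-\frac{\rho^2}s\int\chi u^s\Delta_\gamma\zeta\,dv_\gamma+O(\mathcal E).
\]
We obtain, in the sense of distributions in $t$,
\begin{equation}\label{ode}
I'-\beta I\le\rho^2\mathcal A+C\mathcal E.
\end{equation}

\smallskip
\emph{The size of the errors.} By \eqref{La}, $\mathcal E\le C\|\mathcal R\|_{L^\sigma(dv_\gamma)}$ for every $\sigma>n/(n-s)$. Proposition \ref{decay} shows that
\begin{equation}\label{E}
\mathcal E\text{ has order }\min\{3,\,c(n-s)/n\}.
\end{equation}
Since $\ell\le C\rho^a(u+v)^a$ for $0<a\le2$, \eqref{La} shows that $\rho^2|\mathcal A|$ has order $\min\{2,n-s\}$. So the absolute value of the right side of \eqref{ode} has order
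\[
\theta(s)=\min\{2,\,c(n-s)/n\}.
\]
By \eqref{c} we have $c(n-s_0)/n>2$; this is where the value of $p_n$ comes from. As $c(n-s)/n-\beta$ increases with $s$, we get $\theta(s)>\beta$ throughout $(s_0,n)$.

\smallskip
\emph{Lowering the exponent.} Say that $s$ is \emph{admissible} if $\chi\omega u^s$ has order greater than $n-2s$. In that case $e^{-\beta t}I$ is integrable at $-\infty$, by \eqref{I}. So \eqref{ode} can be integrated from $-\infty$:
\begin{equation}\label{int}
I(t)\le e^{\beta t}\int_{-\infty}^te^{-\beta\tau}\bigl(e^{2\tau}\mathcal A+C\mathcal E\bigr)\,d\tau\quad\text{for almost every }t.
\end{equation}
Together with \eqref{I}, this shows that $\chi\omega u^s$ in fact has order $\theta(s)$.

Every $s>n/2$ is admissible, by \eqref{La}. If $s$ is admissible and $s'<s$, then $\chi\omega u^{s'}\le C(\chi\omega u^s)^{s'/s}$ has order $\theta(s)s'/s$. This exceeds $n-2s'$ when $s'$ is close to $s$, uniformly on compact subsets of $(s_0,n)$. Hence every $s\in(s_0,n)$ is admissible.

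\smallskip
\emph{Passing to the limit.} Take $s>s_0$ so close to $s_0$ that $s+2<n$ and that, by \eqref{E}, $e^{-2t}\mathcal E$ is integrable. For almost every $x$ we have $\chi\to1$ and $\rho^{-2}\ell\to\frac n2\max\{u_q,u_*\}^2$. By \eqref{La} the integrand of $\mathcal A$ is uniformly integrable, so $\mathcal A$ has a limit $\mathcal A_s$ as $t\to-\infty$. Since $\beta<2$, \eqref{I} and \eqref{int} give
\[
-Ce^{-2t}\mathcal E\le e^{-2t}I\le\frac{\mathcal A_s}{2-\beta}+o(1).
\]
Therefore $\mathcal A_s\ge0$. Letting $s\downarrow s_0$ proves \eqref{yamabe} on $Y\setminus S$.

Put $\sigma=2n/(n+2)$. By Lemma \ref{u}, $w_q$ is bounded in the dual space $L^{2n/(n-2)}$, and the terms of \eqref{yamabe} without derivatives are bounded in $L^\sigma$, uniformly in $q$. The set $S$ has finite measure in dimension $n-2\sigma$. So there are smooth functions $0\le\eta_j\le1$, equal to $1$ near $S$, with $\eta_j\to0$ in $W^{2,\sigma}$ \cite[Theorem 5.1.9 and Section 3.3]{AH}. Testing with $(1-\eta_j)\zeta$ extends \eqref{yamabe} to $Y$.

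Finally, apply the heat semigroup to \eqref{yamabe} and pair with $e^{\eps\Delta_\gamma}w_q\ge0$. This bounds $\int|de^{\eps\Delta_\gamma}w_q|^2$ independently of $\eps$ and $q$.
\end{proof}

\section{Recovering the collar}

For $a=(\xi_0,y)\in\Hy$ and $m=(x_0,\rho)\in M$, define the \emph{bubbles}
\[
\U_a(\xi)=\frac{2y}{y^2+|\xi-\xi_0|^2},\qquad\U_m(x)=\frac{2\rho}{\rho^2+d_\gamma(x,x_0)^2}.
\]
For each $\xi$, the function $a\mapsto-\log\U_a(\xi)$ is a Busemann function of $\Hy$ at $\xi$. For a function $u$ on $Y$, let $u^m(\xi)=\rho\,u(\exp_{x_0}(\rho\xi))$ be its rescaling at $m$. We write $\|\cdot\|$ for the norm of $L^n(Y)$.

We use the sharp Sobolev inequality \cite{Au,Ta}: for $w\in\dot H^1(\R^n)$,
\[
\int|dw|^2\ge\tfrac{n(n-2)}4|S^n|^{2/n}\Bigl(\int|w|^{2n/(n-2)}\Bigr)^{(n-2)/n},
\]
with equality only for multiples of the functions $\U_a^{s_0}$. Note that $\int\U_a^n=|S^n|$.

\begin{lemma}\label{bubble}
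Let $m_j\to\del M$ and $q_j\in X$, and suppose that no subsequence of $u_{q_j}^{m_j}$ tends to zero locally in measure. Then, along a subsequence, there are asymptotic charts $\alpha_j$ for $X$ such that $\alpha_j^{-1}(q_j)$ converges and
\[
\|u_{\alpha_j(a)}-\U_{\Theta_{m_j}(a)}\|\to0\quad\text{locally uniformly in }a\in\Hy.
\]
\end{lemma}

\begin{proof}
We have $u_*^{m_j}\to0$ in $L^n_{\rm loc}$, and $u_q\le e^{r_*(q)}u_*$ by Lemma \ref{u}(i). So $r_*(q_j)\to\infty$. The $\dot H^1$ and $L^{2n/(n-2)}$ norms of $w_q$ are invariant under rescaling. By Proposition \ref{sub} and Rellich's theorem, a subsequence of $(u_{q_j}^{m_j})^{s_0}$ converges almost everywhere to a nonzero $w\in\dot H^1(\R^n)$, which satisfies
\[
-\Delta w\le\tfrac{n(n-2)}4w^{(n+2)/(n-2)},\qquad V:=\int w^{2n/(n-2)}\le|S^n|.
\]
Testing with $w$ and using the Sobolev inequality gives $|S^n|^{2/n}V^{(n-2)/n}\le V$. Hence $V=|S^n|$, equality holds throughout, and $w=\U_a^{s_0}$ for some $a$. By Lemma \ref{u}(iii) no mass is lost in the limit. Consequently
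\[
\|u_{q_j}-\U_{\Theta_{m_j}(a)}\|\to0\quad\text{and}\quad\vartheta(q_j)\to1.
\]

By Lemma \ref{u}(i), this argument applies to every sequence at bounded distance from $q_j$. So all balls in a limit of $(X,q_j)$ have hyperbolic volume. The limit is therefore $\Hy$, and the convergence is smooth. Let $\alpha_j$ be asymptotic charts with $\alpha_j(o)=q_j$.

Use a diagonal argument on a countable dense subset of $\Hy$, together with the equicontinuity in Lemma \ref{u}(i). This gives a map $F\colon\Hy\to\Hy$ such that, for almost every $\xi$,
\[
u^{m_j}_{\alpha_j(a)}(\xi)\to\U_{F(a)}(\xi)\quad\text{locally uniformly in }a.
\]
Since $d(a,a')=\sup_\xi\log(\U_a(\xi)/\U_{a'}(\xi))$, the map $F$ is $1$-Lipschitz.

Property (ii) of Lemma \ref{u} passes to the limit. Thus for each $a$ and $\tau$, and almost every $\xi$, there is an $a'$ with $d(a,a')=\tau$ and $\U_{F(a')}(\xi)=e^\tau\U_{F(a)}(\xi)$. As $F$ is $1$-Lipschitz, $F(a')$ must be the point at distance $\tau$ from $F(a)$ on the ray toward $\xi$. It follows that $F$ maps each closed ball $\overline B(a,\tau)$ onto $\overline B(F(a),\tau)$. A surjective $1$-Lipschitz map between isometric compact metric spaces is an isometry, so $F$ is an isometry of $\Hy$. Replace $\alpha_j$ by $\alpha_j\circ F^{-1}$.
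\end{proof}

\begin{lemma}\label{match}
For each $\Omega$ there is a closed $2$-thin set $Z'\supset Z$ such that $\|u_{\Psi(m)}-\U_m\|\to0$ as $m\to\del M$ over $\Omega$ and outside $Z'$.
\end{lemma}

\begin{proof}
By Proposition \ref{decay}, $\mathcal R$ has order greater than $2$. Apply Lemma \ref{thin} with $\theta=2$, some $\theta'>2$ close to $2$, and $d\nu=\mathcal R\rho^{-\theta'}d\mu$. Let $Z'$ be the union of the resulting set with $Z$. For a sequence $m_j\to\del M$ outside $Z'$, and each fixed $i$, we have
\[
\rho(m_j)^{-n}\int_{T_i(m_j)}\mathcal R\,d\mu\to0.
\]
In the charts $\Theta_{m_j}$, therefore, any fixed ball eventually lies in $U$. Moreover, the integral of $\mathcal R\,dt$ over the vertical segment from $(\xi,0)$ to $(\xi,1)$ tends to zero locally in measure in $\xi$. When this integral is small, the segment lies in $U$.

Put $q_j=\Psi(m_j)$ and fix $0<y<1$. By \eqref{mono} and the inequality $r_q\le d_g(q,\cdot)$,
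\[
u_{q_j}^{m_j}(\xi)\ge(1-o(1))\,2y^{-1}e^{-d(o,(\xi,y))},
\]
where $o(1)$ tends to zero locally in measure. As $y\to0$, the function $2y^{-1}e^{-d(o,(\xi,y))}$ tends to $\U_o(\xi)$. So Lemma \ref{bubble} applies, and every limiting bubble is at least $\U_o$. All bubbles have the same mass, so it equals $\U_o$.
\end{proof}

\begin{proposition}\label{collar}
There is a diffeomorphism $\Sigma$ of some $M_R$ onto a neighborhood of an end of $X$ such that $\Sigma^*g-h$ tends to zero at $\del M$ with all its derivatives. For almost every $x$, $d_g(\Sigma(x,\rho),\Psi(x,\rho))\to0$ as $\rho\to0$.
\end{proposition}

\begin{proof}
Say that $q$ \emph{matches} $m$ if $\|u_q-\U_m\|<\frac12|S^n|^{1/n}$. If $q_j$ matches $m_j$ and $m_j\to\del M$, then the hypothesis of Lemma \ref{bubble} holds, by Fatou's lemma. Let $\mathcal X_R$ be the set of points that match some $m$ with $\rho(m)<R$.

Fix a dense sequence in $M_{R_0}$. Let $F_0(q)$ be its first term $m$ for which $\|u_q-\U_m\|$ is within $e^{-r_*(q)}$ of its infimum. Rescaling shows that if $m_j\to\del M$ and $\|\U_{m_j}-\U_{m_j'}\|\to0$, then $d(m_j,m_j')\to0$. So Lemma \ref{bubble} implies that the Borel map $F_0$ is asymptotically isometric along every sequence $q_j\in\mathcal X_{R_j}$ with $R_j\to0$.

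Put $F=F_0^\sharp$. By Lemmas \ref{smooth} and \ref{bubble}, there is an $R_1>0$ such that the following hold on the unit neighborhood of $\mathcal X_{R_1}$:
\begin{itemize}
\item $F$ is smooth, and $\frac12g\le F^*h\le2g$;
\item every point $q$ matches $F(q)$;
\item $F^*h-g$ tends to zero with all its derivatives as $\rho\circ F\to0$.
\end{itemize}
Let $\mathcal Y$ be the part of this neighborhood where $\rho\circ F<R_1$. By the second property, $\mathcal Y\subset\mathcal X_{R_1}$. A partial lift to $\mathcal Y$ of a smooth compact path in $Y\times(0,R_1)$ has finite length. It thus has a limit in $X$, and this limit again lies in $\mathcal Y$. So paths can be lifted, and $F\colon\mathcal Y\to Y\times(0,R_1)$ is a covering map.

By Lemma \ref{match}, if $m$ lies over $\Omega$, outside $Z'$ and near $\del M$, then $\Psi(m)\in\mathcal Y$. Moreover $d(F(\Psi(m)),m)\to0$ as $m\to\del M$ in this set. Lifting the short geodesic from $F(\Psi(m))$ to $m$ defines a continuous section $\Sigma_0$ of the covering over the set of such $m$. It does not depend on $\Omega$.

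We now extend this section. For almost every pair $x,x'$ in a coordinate ball of $Y$, the segment $[x,x']$ misses $S$, because $\mathcal H^{n-1}(S)=0$. Next, consider the pairs whose segment lies in $\Omega$ and has length at least $2^{-i}$, and for which $[x,x']\times[2^{-i-1},2^{-i}]$ meets $Z'$. Their measure is at most
\[
C2^i\mu\bigl((Z')^1\cap M_{C2^{-i}}\bigr)\le C2^{-i}.
\]
By the Borel--Cantelli lemma, for almost every pair, $\Sigma_0$ is defined and continuous on $[x,x']\times(0,\eps)$ for some $\eps>0$.

Using polygonal paths with generic vertices, we find a point $x_0$ with the following property. For almost every $x$, every homotopy class of paths from $x_0$ to $x$ contains a path over which $\Sigma_0$ is defined and continuous for small $\rho$. Thus continuation of $\Sigma_0$ from the vertical line over $x_0$ to that over $x$ gives $\Sigma_0$, whatever the homotopy class. Hence there is a global section $\Sigma$ that agrees with $\Sigma_0$ near $\rho=0$ on almost every vertical line.

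Being a section, $\Sigma$ is an embedding, and it has the stated asymptotics. For $R<R_1$ the metric $\Sigma^*g$ is complete on $M_R$. So $\Sigma(M_R)$ is closed in $X$, with compact frontier $\Sigma(Y\times\{R\})$, and it is a neighborhood of an end.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Apply Lemma \ref{gauge} to $h+\chi(\Sigma^*g-h)$, where $\chi$ is a function of $\rho$ that equals $1$ near $0$ and has small support. The resulting metric $\widehat g$ equals $(\Sigma\circ H^{-1})^*g$ near $\del M$, so it is Einstein there with no exceptional set. By Proposition \ref{decay} it is conformally compact of class $C^2$, with boundary metric $\gamma$.

For an Einstein metric with these properties, \cite[Theorem A]{CDLS} provides a $C^{1,\lambda}$ diffeomorphism $\Phi_1$ of a collar, equal to the identity on $\del M$, such that $\Phi_1^*\widehat g$ satisfies \eqref{normal}, (a) and (b). Put $\Phi=\Sigma\circ H^{-1}\circ\Phi_1$.

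It remains to find the boundary value of $\Sigma^{-1}\circ\iota$. For almost every $x$, Lemma \ref{asym} applies to the points $(x,\eps)$ as $\eps\to0$, and $\Sigma$ and $\Psi$ are asymptotic there. Along subsequences, in the M\"obius charts at these points, $\Sigma^{-1}\circ\iota\circ A$ converges locally in measure to an isometry, while $A$ converges to a linear isomorphism. So for each $\delta>0$, the proportion of $B_\gamma(x,\eps)\times[\eps,2\eps]$ on which $\Sigma^{-1}\circ\iota$ is undefined, or moves points by more than $\delta$ in $\overline M$, tends to zero. Integrating over $x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Apply Theorem \ref{B} with $X=M_{1/2}$, $S=\emptyset$ and $\iota$ the identity, and note that $X$ has only one end.

If $\overline g^{\pm1}$ are bounded, then $g$ and $\Phi^*g$ are both comparable to $h$. So $\Phi$ is a quasi-isometry of a Gromov hyperbolic space with boundary $Y$, and it extends to a homeomorphism of $Y$ \cite{BS}. This homeomorphism is the identity, by the statement on boundary values. Every point lies within a bounded distance of the center of an ideal triangle, so $\Phi$ moves points a bounded distance. Hence $\rho\circ\Phi$ is comparable to $\rho$, and $\Phi$ is bi-Lipschitz on $\overline M_R$.
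\end{proof}

\section{Two examples}

\begin{example}\label{ex1}
Theorem \ref{A} fails for $p<2$. Let $Y=\R^n/\mathbb Z^n$, with coordinates $(x',x)$, where $|x|\le\frac12$. Let $X$ be the quotient of $\Hy$ by $\mathbb Z^{n-1}\times2\mathbb Z$. Choose a smooth nondecreasing function $\theta$ that goes from $0$ to $1$ within $[-\frac13,\frac13]$. Choose also a smooth even function $a$, nondecreasing on $[0,\infty)$, equal to a small $\eps>0$ on $[-\frac12,\frac12]$ and to $1$ outside $[-1,1]$. For small $\rho$, put
\[
\Xi(x',x,\rho)=\bigl(x',\;x+\theta(x/\rho),\;\rho^{a(x/\rho)}\bigr).
\]
Where $|x|\ge\rho/2$, this map is a horizontal translation followed by an increasing reparametrization of vertical lines. Where $|x|\le\rho/2$, it sends horizontal segments monotonically onto horizontal segments that fill the remaining gap. So $\Xi$ is a diffeomorphism onto a neighborhood of the end $y=0$ of $X$, and $g=\Xi^*h_0$ is hyperbolic and complete at $\rho=0$.

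The tensor $\overline g$ is Euclidean outside the wedge $|x|\le\rho$. Inside the wedge, $|\overline g|+\rho|\del\overline g|\le C\rho^{-2\eps}$. Hence $\overline g\in W^{1,p}$ if $p(1+2\eps)<2$, and its trace is Euclidean. If $\Phi$ were as in Theorem \ref{A}, the quasi-isometry $\Xi\circ\Phi$ would extend to a homeomorphism of the boundary tori. This homeomorphism would agree almost everywhere with $(x',x)\mapsto(x',x+1_{\{x>0\}})$, which is impossible.
\end{example}

\begin{example}\label{ex2}
Theorem \ref{B} fails for $S=S^{n-2}\subset S^n$. Put $r_0=\sqrt{(n-2)/n}$. On $(\R/2\pi\mathbb Z)\times(r_0,\infty)\times\Hy^{n-1}$, consider the extremal hyperbolic black hole \cite{Bi}
\[
g=V\,d\theta^2+V^{-1}dr^2+r^2g_{\Hy^{n-1}},\qquad V=r^2-1+\frac{2r_0^n}{n-2}\,r^{2-n}.
\]
It satisfies $\Ric(g)=-ng$, and it is complete because $V$ has a double zero at $r_0$. It is smoothly conformally compact along $r=\infty$, with conformal infinity $S^1\times\Hy^{n-1}$, which is conformal to the round $S^n\setminus S^{n-2}$. The manifold has one end. Its Weyl tensor is nonzero and invariant under the isometries of $\Hy^{n-1}$, so it does not decay in that end. The end therefore has no metric of the form \eqref{normal} with the regularity (a) or (b).
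\end{example}

\end{document}
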